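# Calibration Lower Bounds via Blackwell Approachability on Cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal rate for the distance to calibration in sequential binary prediction. For every randomized forecaster, some fixed sequence of $T$ outcomes forces an expected distance of $\Omega(\sqrt T)$. This matches the known upper bound and closes the gap between $T^{1/3}$ and $T^{1/2}$ left open by Qiao and Zheng. The proof gives the conic form of Blackwell approachability to the adversary, who keeps a vector in a cone and normalizes it to choose the next coin. We then combine a local version of this argument with a scale-invariant recursion on a tree. This raises the lower bound for the classical $\ell_1$ calibration error from $\Omega(T^{0.54389})$ to $\Omega(T^{0.56})$. The optimal exponent for that second measure remains open.

## 1 Introduction

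This paper studies *sequential calibration*. In each of $T$ rounds, a forecaster announces $p_t\in[0,1]$ and then observes $y_t\in\{0,1\}$. The bias of a value $p$ and the $\ell_1$ *calibration error* after $t$ rounds are

$$
S_t(p)=\sum_{s\le t:\ p_s=p}(y_s-p),\qquad \mathrm{ECE}_t=\sum_p |S_t(p)|. \tag{1.1}
$$

Foster and Vohra [9] showed that a randomized forecaster can keep this error sublinear against any adversary, and the classical rate is $O(T^{2/3})$. Fair coins force $\Omega(\sqrt T)$. Qiao and Valiant [11] improved the lower bound to $\Omega(T^{0.528})$. Dagan et al. [7] then proved the bounds $\Omega(T^{0.54389})$ and $O(T^{2/3-\varepsilon})$ for a small $\varepsilon>0$.

The error (1.1) is discontinuous in the forecasts. Błasiok et al. [5] therefore proposed to measure the *distance* to the nearest perfectly calibrated forecasts. In the sequential setting, Qiao and Zheng [12] bounded the optimal distance between $\Omega(T^{1/3})$ and $O(\sqrt T)$ and left the gap open. Arunachaleswaran et al. [3] gave a deterministic forecaster with distance at most $2\sqrt T+1$ on every sequence. The usual lower-bound argument fails here, because a forecaster can achieve polylogarithmic distance against fair coins [12].

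*Blackwell approachability* [4] is a standard way to build calibrated forecasters [1, 8] and swap-regret minimizers [2]. Building on the conic lifting of [1], Chakrabarti, Grand-Clément and Kroer [6] solve extensive-form games by working in the conic hull of the strategy set. Normalizing a vector of the cone gives a feasible strategy. It also cancels the first-order change in the vector's squared norm and makes the stepsize irrelevant.

We use this mechanism to prove lower bounds, and obtain **two results**.

**The optimal distance to calibration.** When the adversary runs the conic update, the first-order term has nonnegative expectation. The variance of the outcomes then forces the vector to grow. This gives a lower bound of $\sqrt T/176$ (Theorem 4.1), so the optimal rate is $\Theta(\sqrt T)$.

**A stronger bound for the $\ell_1$ error.** We prove a lower bound of $\Omega(T^{0.56})$ (Theorem 4.5). Like [7, 11], we pass through a game in which signs are placed on a line. Our strategy for this game is new. It tracks positive and negative signs along two separate plays, using a rule that is independent of their relative weight. It also reuses the space that a recursive call leaves free.

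Both bounds hold for outcome sequences fixed in advance. Table 1 compares them with the best published bounds known to us.

| Measure | Earlier lower bound | This paper | Upper bound |
|---|---|---|---|
| Distance to calibration | $T^{1/3}$ [12] | $T^{1/2}$ | $T^{1/2}$ [3, 12] |
| Smooth calibration error | $T^{1/3}$ [12] | $T^{1/2}$ | $T^{1/2}$ [12] |
| $\ell_1$ calibration error | $T^{0.54389}$ [7] | $T^{0.56}$ | $T^{2/3-\varepsilon}$ [7] |

*Table 1: Worst-case expected error of the best forecaster, up to constant factors.*

## 2 Preliminaries on Calibration

**Forecasters.** A forecaster knows $T$ and chooses $p_t$ as a measurable function of $y_1,\dots,y_{t-1}$ and its private randomness. We write $\mu_t$ for the law of $p_t$ when it is fed the fixed prefix $y_1,\dots,y_{t-1}$. Thus $\mu_t$ is a deterministic function of that prefix. We write $u^\pm=\max\{\pm u,0\}$.

**Calibration measures.** Forecasts $p'_1,\dots,p'_T$ are *perfectly calibrated* if their error (1.1) on $y_1,\dots,y_T$ is zero. The distance to calibration and the smooth calibration error [10] are

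$$
\mathrm{CalDist}_T=\min_{p'}\sum_{t=1}^T|p_t-p'_t|,\qquad
\mathrm{smCE}_T=\sup_g\sum_{t=1}^T g(p_t)(y_t-p_t).
$$

Here $p'$ ranges over perfectly calibrated forecasts, and $g$ over $1$-Lipschitz maps from $[0,1]$ to $[-1,1]$. Define

$$
f(p,y)=(y-p)\left(\tfrac12-p,\ 1\right)\in\mathbb R^2,\qquad \|(u,v)\|_\diamond=|u|+4|v|.
$$

**Lemma 2.1.** *The quantity $\|\sum_t f(p_t,y_t)\|_\diamond$ is at most $\frac{11}{2}\mathrm{CalDist}_T$ and at most $\frac92\mathrm{smCE}_T$.*

*Proof.* If $p'$ is perfectly calibrated, grouping rounds by the value of $p'_t$ gives $\sum_t f(p'_t,y_t)=0$. Moreover, $\partial_pf=(2p-y-\frac12,-1)$ has $\diamond$-norm at most $\frac32+4$. This proves the first bound.

For the second, the quantity equals $\sum_t g(p_t)(y_t-p_t)$ for one of the four functions $g(p)=\pm(\frac12-p)\pm4$. In each case $\frac29g$ is admissible. ∎

**The sign game.** We use the following version of the sign-preservation game of [7, 11]. There are $m$ cells, numbered $1,\dots,m$. A *labeler* $\Lambda$ maps each nonempty finite sequence of cells to $+$ or $-$. In a sequence $x=(x_1,\dots,x_k)$, index $i$ receives the label $\Lambda(x_1,\dots,x_i)$.

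- A $+$ at index $i$ *survives* if $x_j>x_i$ for all $j>i$.
- A $-$ at index $i$ *survives* if $x_j<x_i$ for all $j>i$.

Let $P_\Lambda(x)$ and $N_\Lambda(x)$ count the surviving $+$ and $-$ signs. For real $\tau\ge0$, set

$$
\mathrm{val}(m,\tau)=\min_\Lambda\ \max_{x\text{ of length at most }\tau}\ \max\{P_\Lambda(x),N_\Lambda(x)\}.
$$

Survivors of one sign occupy distinct cells, so $\mathrm{val}(m,\tau)\le m$.

**Approachability on a conic hull.** In [6], the strategy set lies in a hyperplane $\langle\cdot,a\rangle=1$. The learner keeps a vector $R$ in the conic hull of this set and plays $R/\langle R,a\rangle$. The update direction is then orthogonal to $R$. This identity is called *hyperplane forcing*, and it bounds the growth of $\|R\|_2$ from above.

## 3 Blackwell Approachability for the Adversary

Our adversary chooses the bias $q$ of a coin. We identify $q\in[\frac14,\frac34]$ with the vector $(1,q-\frac12)$ and set

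$$
a=(1,0),\qquad \mathcal C=\mathrm{cone}\left(\{1\}\times[-\tfrac14,\tfrac14]\right).
$$

Algorithm 1 runs the conic update until the accumulated error is large. It then plays a constant outcome to preserve that error. This last step is the early-stopping device of [11, 12].

> **Algorithm 1: The conic adversary**
>
> 1. **Input:** a forecaster and a stepsize $\eta>0$.
> 2. **Initialization:** $D_0=0\in\mathbb R^2$ and $r=\sqrt T/4$.
> 3. **For** $t=1,\dots,T$:
>    - If $\|D_{t-1}\|_\diamond<r$, set $R_t=\eta(ra+D_{t-1})$ and define $q_t$ by $(1,q_t-\frac12)=R_t/\langle R_t,a\rangle$.
>    - Otherwise, set $q_t=1$ if the second coordinate of $D_{t-1}$ is nonnegative, and $q_t=0$ if it is negative.
>    - Draw $y_t\sim\mathrm{Bernoulli}(q_t)$.
>    - Set $\bar f_t=\mathbb E_{p\sim\mu_t}f(p,y_t)$ and $D_t=D_{t-1}+\bar f_t$.

The algorithm never looks at the realized forecasts, so all outcomes can be generated before play begins. It has four further properties.

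*Feasibility.* If $D_{t-1}=(u,v)$ and $|u|+4|v|<r$, then $4|v|<r+u$. Hence $R_t$ lies in the interior of $\mathcal C$, and $q_t\in[\frac14,\frac34]$.

*Stepsize invariance.* The normalization removes $\eta$. We take $\eta=1$ from now on.

*Halfspace forcing.* Since $R_t=\langle R_t,a\rangle(1,q_t-\frac12)$, we have

$$
\langle R_t,f(p,y)\rangle=\langle R_t,a\rangle\,(q_t-p)(y-p).
$$

Therefore, for every forecast $p$,

$$
\mathbb E_{y\sim\mathrm{Bernoulli}(q_t)}\langle R_t,f(p,y)\rangle=\langle R_t,a\rangle\,(q_t-p)^2\ge0. \tag{3.1}
$$

*Growth of the error.* By (3.1), the forecaster cannot push $R_t$ toward the origin in expectation. The noise of the outcomes therefore accumulates.

**Proposition 3.1.** *Algorithm 1 satisfies $\mathbb E\|D_T\|_\diamond\ge\sqrt T/32$.*

*Proof.* Let $\sigma$ be the first $t$ with $\|D_t\|_\diamond\ge r$, or $T$ if there is none. Put $e=\mathbb E\|D_\sigma\|_\diamond$.

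Condition on a prefix $y_1,\dots,y_{t-1}$ for which $t\le\sigma$. The second coordinate of $\bar f_t$ is $y_t$ minus a constant. Its second moment is thus at least $q_t(1-q_t)\ge\frac3{16}$. By (3.1), the increment

$$
\|ra+D_t\|_2^2-\|ra+D_{t-1}\|_2^2=2\langle R_t,\bar f_t\rangle+\|\bar f_t\|_2^2
$$

has conditional expectation at least $\frac3{16}$.

We have $\|\cdot\|_2\le\|\cdot\|_\diamond$. Also $\|\bar f_t\|_\diamond\le\frac92$, so $\|D_\sigma\|_\diamond\le r+\frac92$. Summing the increments gives

$$
\tfrac3{16}\mathbb E\sigma\le\mathbb E\left[2r\|D_\sigma\|_\diamond+\|D_\sigma\|_\diamond^2\right]\le\left(3r+\tfrac92\right)e.
$$

Markov's inequality gives $\Pr(\sigma<T)\le e/r$, so $\mathbb E\sigma\ge T(1-e/r)$. Consequently

$$
\frac{3T}{16}\le\left(3r+\frac92+\frac{3T}{16r}\right)e=\left(\frac32\sqrt T+\frac92\right)e\le6\sqrt T\,e,
$$

and $e\ge\sqrt T/32$.

Finally, consider a round that uses the second branch. The second coordinate of $D$ grows in absolute value by $b=\mathbb E_{p\sim\mu_t}|y_t-p|$, while the first coordinate changes by at most $b/2$. So $\|D_t\|_\diamond$ does not decrease after time $\sigma$. ∎

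**Remark 3.2 (Comparison with defensive forecasting).** The closest earlier argument we know is due to Vovk [13]. He bounds a kernel calibration error from below by tracking its squared norm. There, the adversary chooses the outcome after seeing the forecast, and the bound is expressed through the forecaster's own variances $p_t(1-p_t)$. In Algorithm 1, a single coin satisfies (3.1) for all forecasts at once, and the cone keeps the variance of that coin bounded below.

## 4 Consequences and Extensions of Algorithm 1

**The distance to calibration.** Our first result follows directly from Proposition 3.1.

**Theorem 4.1.** *For every $T\ge1$ and every randomized forecaster, there is a fixed $y\in\{0,1\}^T$ on which*

$$
\mathbb E\,\mathrm{CalDist}_T\ge\frac{\sqrt T}{176},\qquad \mathbb E\,\mathrm{smCE}_T\ge\frac{\sqrt T}{144}.
$$

*Proof.* The vector $D_T$ is a function of $y$. By Proposition 3.1, some $y$ has $\|D_T\|_\diamond\ge\sqrt T/32$. For this $y$, we have $D_T=\mathbb E\sum_t f(p_t,y_t)$, where the expectation is over the forecaster's randomness. Apply Jensen's inequality and Lemma 2.1. ∎

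With the upper bound of [3], the optimal distance is $\Theta(\sqrt T)$. This holds for deterministic and randomized forecasters, and for oblivious and adaptive adversaries.

**A localized adversary.** To go beyond $\sqrt T$ for the $\ell_1$ error, we create errors in many short intervals and protect them afterwards. Inside an interval, we again use a quadratic potential that grows with the variance. Outside it, we use the forcing inequality with $\operatorname{sign}(q-p)$ in place of $q-p$.

**Proposition 4.2.** *Let $m\ge12$ and $T\ge2m^2\tau$. For every randomized forecaster, there is a fixed $y\in\{0,1\}^T$ on which*

$$
\mathbb E\,\mathrm{ECE}_T\ge\frac m{96}\,\mathrm{val}(m,\tau).
$$

A reduction with this scaling is due to Dagan et al. [7], who refined that of [11]. Appendix A gives a self-contained proof for our version of the game.

**A scale-invariant recursion.** We now bound $\mathrm{val}$ from below. Fix a power of two $m$, and identify cell $i$ with $[\frac{i-1}m,\frac im]$.

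A *node* is a pair $(I,t)$, where $I=[u,v]\subseteq[0,1]$ has length $w>0$ and $t>0$ is a time budget. The node is a *leaf* if $tw^2\le1$. The *scale* of a leaf is the unique power of two $m'$ with $6\le m'w<12$. If the scale is $m$, then the middle third of $I$ contains a cell.

Algorithm 2 defines two random *plays* $\omega^+(I,t)$ and $\omega^-(I,t)$. A play is a pair $(x,z)$, where $x$ is a sequence of cells inside $I$ and $z\in I$ is a *marker*. The play $\omega^+$ aims to leave many $+$ signs to the left of its marker. The play $\omega^-$ aims to leave many $-$ signs to the right of its marker.

> **Algorithm 2: The play $\omega^s(I,t)$, for $s\in\{+,-\}$ and $I=[u,v]$ of length $w$**
>
> 1. **If** $(I,t)$ is a leaf, return $(x,z)$ as follows.
>    - If its scale is $m$, then $x$ consists of the leftmost cell contained in the middle third of $I$. Otherwise $x$ is empty.
>    - The marker is $z=u+2w/3$ if $s=+$, and $z=u+w/3$ if $s=-$.
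> 2. Draw a sign $s'$ that equals $s$ with probability $2/3$.
> 3. Let $I_0=[u+w/5,\ v-w/5]$ and draw $(x',z')\sim\omega^{s'}(I_0,t/3)$.
> 4. Let $I_1=[z',v]$ if $s'=+$, and $I_1=[u,z']$ if $s'=-$.
> 5. Draw $(x'',z'')\sim\omega^s(I_1,2t/3)$ and **return** $(x'x'',z'')$.

Write $W=|I_1|/w\in[\frac15,\frac45]$. Each recursive call multiplies $tw^2$ by a factor in $[\frac2{75},\frac{32}{75}]$, so the recursion terminates.

We analyze a weighted sum of the $+$ signs of $\omega^+$ and the $-$ signs of $\omega^-$. Given $s'=+$, the two plays have the same law for their first part, so they face the same continuation of the labeler. This branch multiplies their weights by $\frac23$ and $\frac13$. The ratio of the weights therefore drifts down the tree, but Algorithm 2 does not depend on it. The analysis uses their geometric mean, with a small correction for extreme ratios. This design follows the principle, stressed in [6], that local rules on a tree should not depend on local scales.

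The second call starts at the marker, so it reuses part of $I_0$. The next proposition, proved in Appendix B, measures the space it receives.

**Proposition 4.3.** *At a non-leaf node, the law of $W$ given $s$ and $s'$ depends only on $(w,t)$. For every $\alpha\in(0,1)$,*

$$
\mathbb E\,W^\alpha\ge\tfrac12\left(0.2^\alpha+0.6^\alpha\right).
$$

**Proposition 4.4.** *There are constants $\gamma>0.56$ and $c>0$ such that, for every real $n\ge2$, some power of two $m$ satisfies*

$$
m\cdot\mathrm{val}\left(m,\frac{5400\,n}{m^2}\right)\ge\frac{c\,n^\gamma}{\log n}.
$$

The proof is in Appendix C. It yields our second result.

**Theorem 4.5.** *There is a constant $c'>0$ such that, for all sufficiently large $T$ and every randomized forecaster, some fixed $y\in\{0,1\}^T$ gives $\mathbb E\,\mathrm{ECE}_T\ge c'\,T^{0.56}$.*

*Proof.* Apply Proposition 4.4 with $n=T/10800$, and put $\tau=5400n/m^2$. Then $T=2m^2\tau$. Since $\mathrm{val}(m,\tau)\le m$, we have $m^2\ge cn^\gamma/\log n$, so $m\ge12$ for large $T$. Proposition 4.2 gives an expected error of $\Omega(T^\gamma/\log T)$, and $\gamma>0.56$. ∎

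## 5 Conclusion

Run by the adversary, the conic form of Blackwell approachability shows that the optimal distance to calibration is $\Theta(\sqrt T)$. Affine test functions already witness the lower bound.

For the $\ell_1$ error, we improve the lower bound to $\Omega(T^{0.56})$ but do not determine the optimal rate. The constants in Algorithm 2 were chosen so that the proof can be checked by hand, and we do not expect them to be optimal. Closing the remaining gap to $T^{2/3-\varepsilon}$ is the main open question.

## A Proof of Proposition 4.2

Fix a forecaster and extend it arbitrarily past round $T$. Set

$$
\delta=\frac1{4m},\qquad H=\frac m6,\qquad\theta=\frac m{48}.
$$

Partition $[\frac14,\frac34)$ into consecutive half-open intervals $J_1,\dots,J_m$ of length $2\delta$. All outcomes below are independent coins with deterministic biases. Expectations include the forecaster's randomness.

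We use one monotonicity fact. If $y\sim\mathrm{Bernoulli}(q)$ and $p\le q$, then Jensen's inequality gives $\mathbb E(S+y-p)^+\ge S^+$ for every real $S$. This and its mirror image imply:

**(M)** A round with bias $q$ does not decrease $\mathbb E\sum_{p\in A}S_t(p)^+$ for any fixed interval $A\subseteq[0,q]$. Nor does it decrease $\mathbb E\sum_{p\in A}S_t(p)^-$ for any fixed interval $A\subseteq[q,1]$.

**Step 1: Epochs and labels.** We turn a sequence of cells into a sequence of epochs. The epoch for cell $x$ uses coins whose bias $q$ is the midpoint of $J=J_x$. Suppose it starts after round $s$. For $t\ge s$, define

$$
U_t^+=\sum_{p\text{ left of }J}S_t(p)^+,\qquad U_t^-=\sum_{p\text{ right of }J}S_t(p)^-,\qquad M_t^\pm=\sum_{p\in J}S_t(p)^\pm,
$$

$$
\Delta_t^\pm=\mathbb E\left[U_t^\pm-U_s^\pm+M_t^\pm\right].
$$

Let $U_t$, $M_t$ and $\Delta_t$ denote the sums over the two signs. By (M), $\Delta_t\ge\mathbb EM_t$.

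The epoch ends at the first $t\ge s$ with $\Delta_t\ge\theta$, so it may be empty. We label it $+$ if $\Delta_t^+\ge\theta/2$ at that time, and $-$ otherwise. Lengths and labels are deterministic functions of the cells chosen so far. Step 2 shows that every epoch ends, so this defines a labeler $\Lambda$.

**Step 2: The total length.** Let $h(S)=S^2/(2H)$ for $|S|\le H$, and $h(S)=|S|-H/2$ otherwise. This function is convex and $1$-Lipschitz, and $0\le h(S)\le|S|$. During an epoch, define

$$
\Phi_t=\sum_{p\notin J}\operatorname{sign}(q-p)\,S_t(p)+\sum_{p\in J}h(S_t(p)).
$$

Consider a round $t+1$ of the epoch. Condition on the past and on the forecast $p=p_{t+1}$. The expected change in $\Phi$ obeys the following bounds.

- If $p\notin J$, it equals $|q-p|\ge\delta$.
- If $p\in J$, it is at least $-\delta$, by Jensen's inequality and the Lipschitz bound.
- If $p\in J$ and $M_t\le H-1$, both $S_t(p)$ and $S_{t+1}(p)$ lie in the quadratic range of $h$. The expected change is then
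$$
\frac{S_t(p)(q-p)}H+\frac{\mathbb E(y_{t+1}-p)^2}{2H}\ge-\delta+\frac3{32H}\ge\delta.
$$

The epoch has not ended at time $t$, so $\mathbb EM_t<\theta$. Since $H-1\ge m/12$, Markov's inequality gives $\Pr(M_t>H-1)\le\frac14$. Therefore

$$
\mathbb E[\Phi_{t+1}-\Phi_t]\ge\tfrac34\delta-\tfrac14\delta=\frac1{8m}.
$$

The identities $\pm S=2S^\pm-|S|$ give

$$
\Phi_t+\mathrm{ECE}_t=2U_t+M_t+\sum_{p\in J}h(S_t(p)).
$$

The right side lies between $2U_t$ and $2U_t+2M_t$. Hence, for every $t$ up to the end of the epoch,

$$
\frac{t-s}{8m}+\mathbb E[\mathrm{ECE}_t-\mathrm{ECE}_s]\le2\Delta_t. \tag{A.1}
$$

Since $\mathrm{ECE}_t\ge0$, the inequality $\Delta_t<\theta$ cannot hold forever. So the epoch ends.

One round changes $\Delta_t$ by at most $1$. Thus, at the end of a nonempty epoch, the left side of (A.1) is at most $2(\theta+1)$. For an empty epoch it is zero. Sum over at most $\tau$ epochs. The error terms telescope to a nonnegative number, so the total length is at most

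$$
16m(\theta+1)\tau\le\tfrac53m^2\tau\le T.
$$

**Step 3: Surviving signs give error.** Choose a sequence $x$ of length at most $\tau$ with $\max\{P_\Lambda(x),N_\Lambda(x)\}\ge\mathrm{val}(m,\tau)$.

Suppose first that the maximum is $P=P_\Lambda(x)$. Run the epochs of $x$, and then use bias $1$ until round $T$. Let $i_1<\dots<i_P$ be the indices of the surviving $+$ signs. Define $\Gamma_0\equiv0$ and

$$
\Gamma_k(t)=\mathbb E\sum_{p<\sup J_{x_{i_k}}}S_t(p)^+.
$$

All biases after epoch $i_k$ lie to the right of $J_{x_{i_k}}$. By (M), $\Gamma_k$ is nondecreasing after that epoch.

Let epoch $i_k$ start after round $s_k$ and end at round $t_k$, and put $t_0=0$. Since $x_{i_1}<\dots<x_{i_P}$, the quantities of epoch $i_k$ satisfy

$$
\Gamma_k(t_k)=\Delta^+_{t_k}+\mathbb EU^+_{s_k}\ge\frac\theta2+\Gamma_{k-1}(s_k)\ge\frac\theta2+\Gamma_{k-1}(t_{k-1}).
$$

It follows that $\mathbb E\,\mathrm{ECE}_T\ge\Gamma_P(T)\ge P\theta/2=mP/96$.

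If the maximum is $N_\Lambda(x)$, finish with bias $0$ and apply the mirror argument to the negative parts.

The outcomes are independent of the forecaster's randomness. By averaging, some fixed outcome sequence attains the same bound. ∎

## B Proof of Proposition 4.3

For a play on $[u,v]$ with marker $z$, define $Z=(z-u)/w$ if $s=+$ and $Z=(v-z)/w$ if $s=-$. We prove the following statement by induction from the leaves:

> The law of $Z$ depends only on $(w,t)$, its mean is $\frac23$, and its variance is at most $\frac19$.

At a leaf, $Z=\frac23$.

At any other node, let $Z'$ and $Z''$ be the corresponding variables of the two recursive calls. For either value of $s'$,

$$
W=\tfrac45-\tfrac35Z'.
$$

By induction, the law of $W$ given $(s,s')$ depends only on $(w,t)$. Moreover $\mathbb EW=\frac25$ and $\operatorname{Var}W\le\frac1{25}$. Hence $\mathbb EW^2\le\frac15$ and $\mathbb E(1-W)^2\le\frac25$.

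Let $\xi$ be the indicator of $s'=s$. It has mean $\frac23$ and is independent of $W$. For either value of $s$, we have $Z=\xi(1-W)+WZ''$. So the law of $Z$ depends only on $(w,t)$, and

$$
Z-\tfrac23=\left(\xi-\tfrac23\right)(1-W)+W\left(Z''-\tfrac23\right).
$$

Given $(\xi,W)$, the variable $Z''$ has mean $\frac23$ and variance at most $\frac19$. Therefore $\mathbb EZ=\frac23$ and

$$
\operatorname{Var}Z\le\tfrac29\cdot\tfrac25+\tfrac19\cdot\tfrac15=\tfrac19.
$$

This completes the induction.

Now let $\varphi(b)=b^\alpha$. Let $g$ be the quadratic that agrees with $\varphi$ at $0.2$ and is tangent to it at $0.6$. For $b\in[0.2,0.8]$, the Hermite remainder formula gives

$$
\varphi(b)-g(b)=\frac{\varphi'''(\zeta)}6\,(b-0.2)(b-0.6)^2\ge0
$$

for some $\zeta\in[0.2,0.8]$, because $\varphi'''>0$.

The leading coefficient of $g$ is a second divided difference of the strictly concave function $\varphi$, so it is negative. The uniform distribution on $\{0.2,0.6\}$ has mean $\frac25$ and second moment $\frac15$. Since $W$ has the same mean and no larger second moment,

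$$
\mathbb EW^\alpha\ge\mathbb Eg(W)\ge\tfrac12\left(g(0.2)+g(0.6)\right)=\tfrac12\left(0.2^\alpha+0.6^\alpha\right).\qquad∎
$$

## C Proof of Proposition 4.4

For a play $(x,z)$, let $P_\Lambda(x,z)$ count the surviving $+$ signs whose cells are contained in $[0,z]$. Let $N_\Lambda(x,z)$ count the surviving $-$ signs whose cells are contained in $[z,1]$. These are at most $P_\Lambda(x)$ and $N_\Lambda(x)$, respectively.

For $j\in\mathbb Z$, define numbers $V_m(w,t,j)\ge0$ recursively. At a leaf, $V_m(w,t,j)=2^{-|j|/2}$ if the scale is $m$, and $V_m(w,t,j)=0$ otherwise. At any other node,

$$
V_m(w,t,j)=\frac23V_m\!\left(\frac{3w}5,\frac t3,j\right)+\frac{\sqrt2}3\,\mathbb E\left[V_m\!\left(Ww,\frac{2t}3,j+1\right)+V_m\!\left(Ww,\frac{2t}3,j-1\right)\right]. \tag{C.1}
$$

Here $W$ has the law given by Proposition 4.3, which does not depend on $m$.

**Lemma C.1.** *For every node $(I,t)$, every labeler $\Lambda$ and every $j\in\mathbb Z$,*

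$$
2^{j/2}\,\mathbb EP_\Lambda(\omega^+(I,t))+2^{-j/2}\,\mathbb EN_\Lambda(\omega^-(I,t))\ge V_m(w,t,j).
$$

*Proof.* We use induction from the leaves. At a leaf of scale $m$, both plays consist of the same cell. It lies to the left of the marker of $\omega^+$ and to the right of the marker of $\omega^-$. Whichever label it receives, the left side is at least $2^{-|j|/2}$. Other leaves are trivial.

At a non-leaf node, let $\Lambda'(\cdot)=\Lambda(x'\,\cdot)$ be the continuation of the labeler after the first call. Every sign counted in the second call is also counted in the whole play.

If $s'=+$, all later cells and the final marker lie in $[z',v]$. So the $+$ signs counted in $(x',z')$ are counted in the whole play too. If $s'=-$, the same holds for the $-$ signs.

Write $\omega_0^\pm=\omega^\pm(I_0,t/3)$ and $\omega_1^\pm=\omega^\pm(I_1,2t/3)$. Let $\mathbb E_\pm$ denote expectation given $s'=\pm$. Then

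$$
\begin{aligned}
\mathbb EP_\Lambda(\omega^+)&\ge\tfrac23\mathbb EP_\Lambda(\omega_0^+)+\tfrac23\mathbb E_+P_{\Lambda'}(\omega_1^+)+\tfrac13\mathbb E_-P_{\Lambda'}(\omega_1^+),\\
\mathbb EN_\Lambda(\omega^-)&\ge\tfrac23\mathbb EN_\Lambda(\omega_0^-)+\tfrac13\mathbb E_+N_{\Lambda'}(\omega_1^-)+\tfrac23\mathbb E_-N_{\Lambda'}(\omega_1^-).
\end{aligned}
$$

Multiply these inequalities by $2^{j/2}$ and $2^{-j/2}$, respectively, and add them. By induction, the first terms contribute at least $\frac23V_m(3w/5,t/3,j)$.

The two $\mathbb E_+$ terms use the same law of $(x',z')$. Their coefficients are

$$
\tfrac23\,2^{j/2}=\tfrac{\sqrt2}3\,2^{(j+1)/2},\qquad \tfrac13\,2^{-j/2}=\tfrac{\sqrt2}3\,2^{-(j+1)/2}.
$$

Condition on $(x',z')$ and apply the induction hypothesis to the node $(I_1,2t/3)$, the labeler $\Lambda'$ and the index $j+1$. Treat the two $\mathbb E_-$ terms in the same way, with index $j-1$. The resulting lower bound is (C.1). ∎

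For $\gamma\in(\frac12,1)$, put $\alpha=2\gamma-1$ and

$$
\rho(\gamma)=\frac23\cdot0.6^\alpha\cdot3^{-\gamma}+\frac{2\sqrt2}3\cos\!\left(\frac\pi{100}\right)\frac{0.2^\alpha+0.6^\alpha}2\left(\frac23\right)^\gamma.
$$

At $\gamma=0.56$ we have $\alpha=0.12$, and

$$
0.6^{0.12}>0.9405,\qquad 0.2^{0.12}>0.8243,\qquad 3^{-0.56}>0.5405,
$$

$$
(2/3)^{0.56}>0.7968,\qquad 2\sqrt2/3>0.9428,\qquad \cos(\pi/100)>0.9995.
$$

Thus $\rho(0.56)>0.3388+0.6625>1$. By continuity, we can fix $\gamma\in(0.56,1)$ with $\rho(\gamma)\ge1$.

Let $\psi(j)=\cos(\pi j/100)$ for $|j|\le50$, and $\psi(j)=0$ otherwise.

**Lemma C.2.** *For every node and every $j\in\mathbb Z$, with the sum taken over powers of two,*

$$
\sum_m m\,V_m(w,t,j)\ge2^{-25}\,w^\alpha t^\gamma\,\psi(j).
$$

*Proof.* The right side vanishes for $|j|\ge50$, so assume $|j|\le49$.

At a leaf of scale $m$, the left side is at least $2^{-25}m$. The claim follows because $w^\alpha t^\gamma=(tw^2)^\gamma/w\le1/w\le m$.

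At any other node, insert the induction hypothesis into (C.1). Use Proposition 4.3 and the identity

$$
\psi(j+1)+\psi(j-1)=2\cos(\pi/100)\,\psi(j).
$$

This bounds the left side from below by $\rho(\gamma)\cdot2^{-25}w^\alpha t^\gamma\psi(j)$, and $\rho(\gamma)\ge1$. ∎

*Proof of Proposition 4.4.* Start at the node $([0,1],n)$, which is not a leaf. Every leaf reached from it has $tw^2>\frac2{75}$. If its scale is $m$, then $w<12/m$, and so $t>m^2/5400$.

The budgets of the leaves visited in one play sum to $n$. Hence every play built for the scale $m$ has at most $5400n/m^2$ cells. Lemma C.1 with $j=0$, applied to an optimal labeler, gives

$$
V_m(1,n,0)\le2\,\mathrm{val}\left(m,\frac{5400\,n}{m^2}\right).
$$

In particular, $V_m(1,n,0)=0$ when $m^2>5400n$, so only $O(\log n)$ powers of two contribute. Lemma C.2 gives $\sum_m mV_m(1,n,0)\ge2^{-25}n^\gamma$. The largest term of this sum provides the required $m$. ∎
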